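# A linear Cwikel–Lieb–Rozenblum bound and the uniform Weyl law for the three-dimensional Pauli operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Pauli operator $[\sigma\cdot(-i\nabla-A)]^2-V$ on $\mathbb R^3$, with $B=\operatorname{curl}A$, has at most
$$C\big(\|V_+\|_{3/2}^{3/2}+\|B\|_{3/2}\|V_+\|_{3/2}^{1/2}+\|\nabla B\|_1\big)$$
negative eigenvalues. This bound is scale invariant and linear in the field. We then prove the magnetic Weyl law, for the counting function and the Riesz means, uniformly in the field strength for fields of arbitrary direction. It holds for fields of bounded variation and for continuous fields without zeros. For fields with zeros, it can fail under every modulus of continuity weaker than Lipschitz.

## 1. Introduction

Throughout, $A\in L^3_{\rm loc}(\mathbb R^3;\mathbb R^3)$ and $B=\operatorname{curl}A\in L^{3/2}_{\rm loc}$. Put $\Pi=-i\nabla-A$ and $D=D_A=\sigma\cdot\Pi$. For open $\Omega$, let $N(A,V;\Omega)$ be the maximal dimension of a space of $H^1$ spinors, compactly supported in $\Omega$, on which $\|D\psi\|^2-\int V|\psi|^2$ is negative definite. This is the number of negative Dirichlet eigenvalues of $D^2-V$. The Riesz means are
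$$M_0=N,\qquad M_\gamma(A,V;\Omega)=\gamma\int_0^\infty\lambda^{\gamma-1}N(A,V-\lambda;\Omega)\,d\lambda\quad(\gamma>0).$$
We omit $\Omega$ when it is $\mathbb R^3$. The Riesz means of $[\sigma\cdot(-ih\nabla-\mu A)]^2-V$ are
$$M^{h,\mu}_\gamma(V;\Omega)=h^{2\gamma}M_\gamma(\mu A/h,V/h^2;\Omega).$$
Define the Landau density
$$P_0(b,v)=\frac b{2\pi^2}\Big(v_+^{1/2}+2\sum_{k\ge1}(v-2kb)_+^{1/2}\Big),\qquad P_0(0,v)=\frac{v_+^{3/2}}{3\pi^2},$$
and $P_\gamma(b,v)=\gamma\int_0^\infty\lambda^{\gamma-1}P_0(b,v-\lambda)\,d\lambda$. The *uniform Weyl law* is the statement
$$\lim_{h\to0}\ \sup_{\mu\ge0}\ \frac1{1+\mu h}\Big|h^3M_\gamma^{h,\mu}(V;\Omega)-\int_\Omega P_\gamma(\mu h|B|,V)\,dx\Big|=0.\tag{W}$$

### Previous results

Lieb, Solovej and Yngvason [LSY] proved (W) for constant fields and $\gamma=1$. Sobolev [So] proved it for fields of constant direction and $\gamma>1/2$. For arbitrary direction he needed $\mu h\le C$ and $\gamma\ge1$. Balinsky, Evans and Lewis [BEL] extended both results to $\gamma\ge0$, in the constant-direction case for eigenvalues below a fixed negative level. They pointed to the lack of a suitable Cwikel–Lieb–Rozenblum (CLR) inequality. Erdős and Solovej [ES2] reached $\mu\ll h^{-3}$ for regular fields of arbitrary direction and $\gamma=1$.

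Uniformity in $\mu$ requires eigenvalue bounds that are linear in $B$. Treating the spin term as a potential gives $N\le C\int(V_++|B|)^{3/2}$. For $\gamma=1$, the power $3/2$ of the field (see for example [Sh]) was lowered to $17/12$ in [BFG] and to $5/4$ in [ES1]. Erdős and Solovej [ES3, ES4] finally obtained linear bounds on the eigenvalue sum and on the density of zero modes, using pointwise control of at least four derivatives. They announced (W) for $C^4$ fields and $\gamma=1$ in [ES3], with the proof to appear separately. I know of no published proof. For CLR bounds in two dimensions, see [BK].

### New results

Let $I_0(B)=\int|\nabla B|$ be the total variation of $B$. For $\gamma>0$ and $B\in W^{1,1}_{\rm loc}$ put
$$I_\gamma(B)=\int_{\{B\ne0\}}|\nabla B|^{1+\gamma}|B|^{-\gamma/2}\,dx .$$

**Theorem 1.** *Let $\gamma\ge0$, $p=\gamma+3/2$, $V,B\in L^p(\mathbb R^3)$ and $I_\gamma(B)<\infty$. For every $\eta\in(0,1]$,*
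$$M_\gamma(A,V)\le C_\gamma\Big(\eta^{-2}\|V_+\|_p^p+\eta^{2\gamma+1}\|B\|_p^p+\eta^\gamma I_\gamma(B)\Big).\tag{1}$$
*In particular,*
$$N(A,V)\le C\Big(\|V_+\|_{3/2}^{3/2}+\|B\|_{3/2}\|V_+\|_{3/2}^{1/2}+\int|\nabla B|\Big),\qquad\dim\ker D_A\le C\int|\nabla B| .\tag{2}$$

The choice $\eta^2=\min(1,\|V_+\|_p/\|B\|_p)$ makes (1) linear in the field strength for every $\gamma$, and gives the first bound in (2). The second follows by taking $V=\varepsilon e^{-|x|^2}$ and $\varepsilon\to0$. Integration by parts gives $I_1(B)\le2\int|\Delta B||B|^{1/2}$ for $B\in C_c^2$, so the case $\gamma=1$ covers all such fields, whatever their zeros. It does not contain the inequality of [ES3], which is local.

**Theorem 2.** *The law* (W) *holds in each of the following cases.*

*(a) $\Omega$ is any open set, $\gamma\ge0$, $V\in L^p(\Omega)$, and $B$ is as in Theorem 1.*

*(b) $\Omega=\mathbb R^3$, $\gamma\ge0$, $V$ is continuous with $\limsup_{|x|\to\infty}V<0$, and every point has a neighbourhood in which $B$ is either of bounded variation, or continuous and nowhere zero.*

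*(c) $\Omega=\mathbb R^3$, $\gamma=1$, $V\in L^1\cap L^{5/2}$, and $B\in C^4$ is bounded together with its first four derivatives.*

For $\gamma=0$, part (a) counts all negative eigenvalues, assuming only $V,B\in L^{3/2}$ and $\int|\nabla B|<\infty$. Part (b) puts no condition on $B$ at infinity and needs no derivatives of $B$ away from its zeros. Part (c) is the theorem announced in [ES3], for fields with bounded $C^4$ norm.

Near the zeros of $B$, a full derivative is needed.

**Theorem 3.** *Let $\omega$ be a concave modulus of continuity with $\omega(r)/r\to\infty$ as $r\to0$. There is a compactly supported magnetic field with $|B(x)-B(y)|\le C\omega(|x-y|)$ such that*
$$\limsup_{\mu\to\infty}\mu^{-1}M^{h,\mu}_\gamma(V)=\infty$$
*for all $h>0$, all $\gamma\ge0$, and all $V$ with $V\ge1$ on the unit ball.*

Thus, for $V$ as in (b), (W) holds for all Lipschitz fields and can fail in every Hölder class $C^\alpha$, $\alpha<1$.

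No term in the first bound of (2) can be dropped. The first is needed when $B=0$. The second is needed by Theorem 2 with $V=|B|$ and $\mu h\to\infty$. The third is needed, and the bound on the kernel has the right order, by the zero modes of Section 5.

**Method.** As in [ES4], we extract from $D^2$ the kinetic energy along the field and keep only a small fraction of the transverse energy. Here that fraction is set by a variable weight, which measures the oscillation of $B$ on a magnetic length scale like that of [Sh]. An inequality of Serre [Se] then gives an anisotropic Sobolev inequality without any use of field lines. For (W) we compare with a torus, following [CdV, So], and count states there by spectral flow, an idea of Vafa and Witten [VW]. Spin polarization turns their lower bound into an asymptotic equality.

## 2. Standard tools

Write $\mathbb B(x,r)$ for an open ball. For compactly supported $H^1$ spinors,
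$$\langle D\psi,D\xi\rangle=\langle\Pi\psi,\Pi\xi\rangle-\langle\psi,\sigma\cdot B\,\xi\rangle.\tag{3}$$
The diamagnetic and Sobolev inequalities give
$$\|u\|^2_{L^6(\mathbb B(x,r))}\le C\int_{\mathbb B(x,r)}\big(|\Pi u|^2+r^{-2}|u|^2\big).\tag{4}$$

**Localization.** $N$ is gauge invariant and superadditive over disjoint open sets. Suppose that finitely many smooth real functions satisfy $\sum\chi_i^2=1$ on $\Omega$ and $\operatorname{supp}\chi_i\subset\Omega_i$. The IMS formula gives
$$N(A,V;\Omega)\le\sum_iN\Big(A,V+\sum_k|\nabla\chi_k|^2;\Omega_i\Big).$$

**Serre's inequality** [Se, Theorem 2.3]. If $S$ is a compactly supported Lipschitz field of positive semidefinite symmetric $3\times3$ matrices, then
$$\int(\det S)^{1/2}\le C\Big(\int|\operatorname{div}S|\Big)^{3/2}.\tag{5}$$

**Sobolev implies CLR** [FLS, §§2.2–2.3]. On a ball $O$, let $\mathsf M$ be a bounded, real symmetric, uniformly positive matrix field. Let $Z\ge0$ and $\tau\ge c>0$ be bounded, and put $q_A[u]=\int(\langle\Pi u,\mathsf M\Pi u\rangle+Z|u|^2)$ on $H^1_0(O)$. If $(\int\tau|u|^6)^{1/3}\le C_0\,q_0[u]$, then $q_A-\int F|u|^2$ has negative index at most
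$$CC_0^{3/2}\int F_+^{3/2}\tau^{-1/2}.\tag{6}$$
This is the magnetic theorem of [FLS], applied in $L^2(O,\tau\,dx)$. Its hypotheses hold because $q_0$ is a Dirichlet form and, for $0\le f\le|u|$,
$$\operatorname{Re}q_A[f\operatorname{sgn}u,u]-q_0[f,|u|]=\int_{\{u\neq0\}} f|u|\langle j,\mathsf Mj\rangle\ge0,\qquad j=\operatorname{Re}(\Pi u/u).$$

## 3. Proof of Theorem 1

Constants may depend on $\gamma$. Let $\nu$ be the measure $|\nabla B|$. Let $I(\cdot)$ be the measure defined by the integrand of $I_\gamma(B)$, and write $I=I_\gamma(B)$. We shall fix a large absolute constant $K$. Until then, dependence on $K$ is shown explicitly.

### 3.1. The magnetic length

If $\mathbb B$ is a ball of radius $r$ with $\|B\|_{L^{3/2}(\mathbb B)}\le K$, then
$$r^{-2\gamma}\nu(\mathbb B)^{1+\gamma}\le C_KI(\mathbb B),\qquad\int_{\mathbb B}|B|^p\le C_K\big(r^{-2\gamma}+I(\mathbb B)\big).\tag{7}$$
For $\gamma=0$ this is trivial. For $\gamma>0$, scale to $r=1$. The first bound is Hölder's inequality. The second is the Gagliardo–Nirenberg inequality
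$$\|f\|_{p/a}\le C\|\nabla f\|_{1+\gamma}^\theta\|f\|_{3/(2a)}^{1-\theta}+C\|f\|_{3/(2a)}$$
with $f=|B|^a$, $a=\frac{\gamma+2}{2\gamma+2}$ and $\theta=\frac{\gamma+2}{2\gamma+3}$. Indeed, $\int_{\mathbb B}|\nabla f|^{1+\gamma}\le I(\mathbb B)$ and $\theta p/a=1+\gamma$.

Assume for now that $\|B\|_{L^{3/2}(\mathbb R^3)}>K$. Let $r(x)$ be the largest $r$ with $\|B\|_{L^{3/2}(\mathbb B(x,r))}=K$. This function is positive and $1$-Lipschitz. Define the closed set
$$G=\{x:\nu(\mathbb B(x,r(x)))\le1\}.$$
For $x\notin G$, (7) gives $\int_{\mathbb B}|B|^p\le C_KI(\mathbb B)$ on $\mathbb B=\mathbb B(x,r(x))$. Besicovitch's covering theorem, applied to bounded parts of $G^c$, yields
$$\int_{G^c}|B|^p\le C_KI.\tag{8}$$

Assume also that $G\neq\emptyset$, and put $\rho=r/20$. Choose a maximal family of points $x_j\in G$ such that the balls $\mathbb B(x_j,\rho_j/4)$ are disjoint, where $\rho_j=\rho(x_j)$. Then the balls $\mathbb B(x_j,\rho_j)$ cover $G$. Set
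$$U=\bigcup_j\mathbb B(x_j,3\rho_j),\qquad U_j=\mathbb B(x_j,4\rho_j),\qquad U_j^*=\mathbb B(x_j,16\rho_j).$$
Since $\rho\asymp\rho_j$ on $U_j^*$, these balls have bounded overlap. Call $i,j$ *neighbours* if $U_i\cap U_j\ne\emptyset$. Then $2/3\le\rho_i/\rho_j\le3/2$ and $U_i\subset U_j^*$. Each index has at most $\Delta$ neighbours, where $\Delta\geq1$ is absolute.

Let $B_j$ be the mean of $B$ over $U_j^*$. The Poincaré–Sobolev inequality gives
$$\|B-B_j\|_{L^{3/2}(U_j^*)}\le C\nu(U_j^*)\le C.\tag{9}$$
It also bounds the norm of $B-B_j$ on $\mathbb B(x_j,r(x_j))$ by $C$. Hence $|B_j|\ge cK\rho_j^{-2}$ for large $K$. By (9), every ball $\mathbb B\subset U_j^*$ of radius at least $\rho_j/4$ then has $\|B\|_{L^{3/2}(\mathbb B)}\ge1$, and so
$$\rho_j^{-2\gamma}\le C\int_{\mathbb B}|B|^p.\tag{10}$$

### 3.2. The weight

Put $g(x)=\operatorname{dist}(x,G)/\rho(x)$, so that $\{g\le1\}\subset U$. Call $j$ a *boundary index* if $U_j$ meets $\{g\ge1/2\}$. In that case $U_j^*\setminus G$ contains a ball of radius $\rho_j/4$. Set $m_j=1$ for boundary indices and $m_j=\nu(U_j^*)$ otherwise. By (7), (8), (10) and bounded overlap,
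$$\sum_jm_j^{1+\gamma}\rho_j^{-2\gamma}\le C_KI,\qquad\sum_j\rho_j^{-2\gamma}\le C\|B\|_p^p .$$
Let $d(i,j)$ be the distance in the neighbour graph, and define
$$\tau_i=\max\Big\{\eta,\ \sup_jm_j(3\Delta)^{-d(i,j)}\Big\}.$$
Then $\max(\eta,\nu(U_i^*))\le\tau_i\le1$, and $\tau_i\le3\Delta\tau_j$ for neighbours. At most $\Delta^k$ indices $i$ have $d(i,j)=k$, and they satisfy $\rho_i\ge(2/3)^k\rho_j$. Since $\Delta(3\Delta)^{-1-\gamma}(3/2)^{2\gamma}\le1/3$, summing a geometric series gives
$$\sum_i\tau_i^{1+\gamma}\rho_i^{-2\gamma}\le C_KJ,\qquad J:=\eta^{1+\gamma}\|B\|_p^p+I.\tag{11}$$

Take a smooth partition of unity $\phi_j$ on $U$, subordinate to the $U_j$, with $|\nabla\phi_j|\le C/\rho_j$. On $U$ define
$$\tau=\sum\tau_j\phi_j,\qquad\widetilde B=\sum B_j\phi_j,\qquad b=|\widetilde B|,\qquad n=\widetilde B/b,\qquad\beta=B-\widetilde B .$$
For neighbours, comparing (9) for $i$ and $j$ on $U_i$ gives $|B_i-B_j|\le C\tau_j\rho_j^{-2}$. Therefore $|\widetilde B-B_j|+\rho_j|\nabla\widetilde B|\le C\tau_j\rho_j^{-2}$ on $U\cap U_j$. On this set, for large $K$,
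$$\tau\asymp\tau_j,\qquad|\nabla\tau|+|\nabla n|\le C\tau/\rho,\qquad b\ge cK\rho^{-2},\qquad\|\beta\|_{L^{3/2}(U\cap U_j)}\le C\tau_j.\tag{12}$$
Now fix $K$ so large that, in addition,
$$\rho^{-2}\le b,\qquad|\nabla\tau|^2\le b\tau^2\quad\text{on }U.\tag{13}$$

We have $\tau=1$ on $U\cap\{g\ge1/2\}$, so $\tau$ extends smoothly by $1$ outside $U$. Put
$$\chi=\min\{1,(3-4g)_+\},\qquad\tilde n=\chi n,\qquad Z=\tau\rho^{-2}1_U,\qquad\mathfrak b=|B|+\rho^{-2}1_U .$$
The cutoff $\chi$ is supported in $U$, and $\tau=1$ wherever $\chi\ne1$. Thus
$$\eta\le\tau\le1,\qquad\tau+|\tilde n|^2\ge1,\qquad|\nabla\tau|^2+|\nabla\tilde n|^2+|\nabla\chi|^2\le C\tau Z.\tag{14}$$
Finally, (7), (8) and (11) give
$$\int\tau^{1+\gamma}\mathfrak b^p\le CJ.\tag{15}$$

In the excluded cases, $G=\emptyset$ or $\|B\|_{3/2}\le K$, we have $\|B\|_p^p\le CI$. In the first case this is (8). In the second it follows from (7) with $r\to\infty$ if $\gamma>0$, and from Sobolev's inequality if $\gamma=0$. We then take $U=\emptyset$, $\tau=1$ and $\chi=0$, so (14) and (15) still hold.

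### 3.3. The energy along the field

Define
$$\|\psi\|_*^2=\int\big(\tau|\Pi\psi|^2+Z|\psi|^2\big),\qquad q_A[\psi]=\int\tau^{-1}|\tilde n\cdot\Pi\psi|^2+\|\psi\|_*^2 .$$

**Lemma 4.** *For compactly supported $H^1$ spinors,*
$$q_A[\psi]\le C\int\big(\tau^{-1}|D\psi|^2+\tau\mathfrak b|\psi|^2\big).$$

*Proof.* Applying (3) to $\tau^{1/2}\psi$ and using (14) gives
$$\|\psi\|_*^2\le C\int\big(\tau|D\psi|^2+\tau\mathfrak b|\psi|^2\big).$$
It remains to bound $\int\tau^{-1}|\tilde n\cdot\Pi\psi|^2$ by $CR^2$, where
$$R^2=\int\tau^{-1}|D\psi|^2+\|\psi\|_*^2 .$$
By (14) we may replace $\psi$ by $\chi\psi$ and $\tilde n$ by $n$. So assume that $\psi$ is supported in $U$.

Let $\Lambda_\pm=(1\pm\sigma\cdot n)/2$, and put
$$\varphi=\Lambda_-\psi,\qquad\xi=\varphi/\tau,\qquad Y^2=\int\tau^{-1}\big(|\Pi\varphi|^2+b|\varphi|^2\big).$$
By (13), $\|\xi\|_*\le CY$. Since $\sigma\cdot\widetilde B\,\xi=-b\xi$, identity (3) reads
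$$\langle\Pi\psi,\Pi\xi\rangle+\int\tau^{-1}b|\varphi|^2=\langle D\psi,D\xi\rangle+\langle\psi,\sigma\cdot\beta\,\xi\rangle.\tag{16}$$
The first term on the right is at most $CRY$ in modulus. By (12), (4) and bounded overlap, the second is at most
$$C\sum_j\tau_j\|\psi\|_{L^6(U_j)}\|\xi\|_{L^6(U_j)}\le C\|\psi\|_*\|\xi\|_*\le CRY .$$
On the left, write $\xi=\Lambda_-\xi$ and move $\Lambda_-$ onto $\psi$. The two commutators give
$$|\langle\Pi\psi,\Pi\xi\rangle-\langle\Pi\varphi,\Pi\xi\rangle|\le C\int|\nabla n|\big(|\psi||\Pi\xi|+|\Pi\psi||\xi|\big)\le C\|\psi\|_*\|\xi\|_* .$$
By (13),
$$\operatorname{Re}\langle\Pi\varphi,\Pi\xi\rangle\ge\tfrac12\int\tau^{-1}\big(|\Pi\varphi|^2-b|\varphi|^2\big).$$
Hence (16) gives $Y^2\le CRY$, that is, $Y\le CR$.

Since $\Lambda_+\sigma_k\Lambda_+=n_k\Lambda_+$, we have
$$\Lambda_+D\psi=\Lambda_+\,n\cdot\Pi\psi+\sum_k\Lambda_+\sigma_k\Lambda_-\Pi_k\psi .$$
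Consequently, pointwise,
$$|n\cdot\Pi\psi|\le|D\psi|+C|\Lambda_-\Pi\psi|\le|D\psi|+C|\Pi\varphi|+C\tau\rho^{-1}|\psi| .$$
Square, divide by $\tau$ and integrate. ∎

### 3.4. Conclusion

For real $u\in C_c^\infty$, apply (5) to
$$S=u^4(\tilde n\otimes\tilde n+\tau\,\mathrm{Id}).$$
By (14), $\det S=u^{12}\tau^2(\tau+|\tilde n|^2)\ge u^{12}\tau^2$, and
$$\Big(\int\tau u^6\Big)^{2/3}\le C\int|u|^3\big(|\tilde n\cdot\nabla u|+\tau|\nabla u|+(\tau Z)^{1/2}|u|\big)\le C\Big(\int\tau u^6\Big)^{1/2}q_0[u]^{1/2}.$$
This is the Sobolev inequality required for (6), with $\mathsf M=\tau^{-1}\tilde n\otimes\tilde n+\tau\,\mathrm{Id}$. Its constant is the same on every ball.

If $\|D\psi\|^2<\int(V-\lambda)|\psi|^2$, then Lemma 4 and $\tau\ge\eta$ give
$$q_A[\psi]<C\eta^{-1}\int(V-\lambda+\eta\tau\mathfrak b)|\psi|^2.$$
The form $q_A$ acts separately on the two spin components, so (6) yields
$$N(A,V-\lambda)\le C\eta^{-3/2}\int\tau^{-1/2}(V+\eta\tau\mathfrak b-\lambda)_+^{3/2}.$$
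Set $\lambda=0$ if $\gamma=0$, and integrate in $\lambda$ otherwise. We obtain
$$M_\gamma(A,V)\le C\eta^{-3/2}\int\tau^{-1/2}(V_++\eta\tau\mathfrak b)^p\le C\eta^{-2}\|V_+\|_p^p+C\eta^\gamma\int\tau^{1+\gamma}\mathfrak b^p .$$
Now (15) proves (1). ∎

## 4. Proof of Theorem 2

The function $P_0$ is homogeneous of degree $3/2$. Comparing its sum with an integral gives
$$\Big|P_0(b,v)-\frac{v_+^{3/2}}{3\pi^2}\Big|\le Cbv_+^{1/2},\qquad\Big|P_0(b,v)-\frac{bv_+^{1/2}}{2\pi^2}\Big|\le Cv_+^{3/2}.$$
This implies the following.

**(P)** The function $P_\gamma(sb,v)/(1+s)$ extends continuously to $(s,b,v)\in[0,\infty]\times[0,\infty)\times\mathbb R$, and is at most $C(v_+^p+bv_+^{p-1})$.

Since $[0,\infty]$ is compact, dominated convergence shows that the approximations of $B$ and $V$ used below change the normalized Weyl integral by amounts that tend to zero uniformly in $s$.

In this section $\mathbb B=\mathbb B(0,2)$, and $X$ denotes either $BV$ or $L^\infty$. For $1<q<\infty$, a divergence-free $\beta\in L^q(\mathbb B)$ is the curl of some $a$ with $\|a\|_{W^{1,q}}\le C_q\|\beta\|_q$ [CM]. Take $q=3/2$ if $X=BV$, and $q=4$ if $X=L^\infty$. Then, for $\zeta\in C_c^\infty(\mathbb B)$,
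$$\|\zeta a\|_3+\|\operatorname{curl}(\zeta a)\|_X\le C_\zeta\|\beta\|_{X(\mathbb B)}.\tag{17}$$
Cutting off the vector potential in this way and applying (2) gives, for $\Omega\Subset\mathbb B$,
$$N(A,V;\Omega)\le C_\Omega\big(1+\|V\|_{L^{3/2}(\Omega)}^{3/2}\big)\big(1+\|B\|_{BV(\mathbb B)}\big).\tag{18}$$

### 4.1. Counting on a torus

Let $T=\mathbb R^3/\mathbb Z^3$ and let $b$ be a positive multiple of $2\pi$. Let $a\in L^3(T)$ and $\beta=\operatorname{curl}a$. Consider the operator $D$ with potential $(0,bx_1,0)+a$, on spinors that are periodic in $x_2,x_3$ and satisfy $\psi(x+e_1)=e^{ibx_2}\psi(x)$. The perturbation $\sigma\cdot a$ has relative bound zero, so $D$ is self-adjoint on $H^1$ with compact resolvent. Let $N_T(E)$ be the number of its eigenvalues in $(-E,E)$.

**Lemma 5.** *There are absolute constants $C,E_0$ with the following property. For each $E\ge E_0$ there is $\varepsilon>0$ such that $\|a\|_3+\|\beta\|_{X(T)}\le\varepsilon b$ implies*
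$$P_0(b,(E-1)^2)-C(E^2+b)\le N_T(E)\le P_0(b,(E+1)^2)+C(E^2+b).$$

The point is that $\varepsilon$ does not depend on $b$, so $a$ may be arbitrarily large.

*Proof.* Write $D^0$ for the operator with $a=0$. The eigenvalues of $(D^0)^2$ are $(2\pi m)^2+2kb$ with $m\in\mathbb Z$. The multiplicity is $b/2\pi$ for $k=0$ and $b/\pi$ for $k\ge1$. So the count for $D^0$ is $P_0(b,E^2)+O(E^2+b)$.

If $b\le E^3$, then (3) and (4) give $\|\sigma\cdot a\,\psi\|\le C_E\varepsilon(\|D^0\psi\|+\|\psi\|)$. The claim follows from the min–max principle.

Now let $b>E^3$. It suffices to prove $N_T(E)=bE/2\pi^2+O(b)$. Consider
$$D_t=D+t\sigma_3,\qquad0\le t\le2\pi .$$
The endpoints are conjugate by $e^{2\pi ix_3}$, for every $a$. By homotopy invariance, the spectral flow through a level $\lambda$ is therefore independent of $a$ and $\lambda$. Compute it for $a=0$ and $\lambda=1$. The lowest Landau level gives the eigenvalues $2\pi m+t$, each of multiplicity $b/2\pi$, and all others have modulus at least $\sqrt{2b}$. So the flow is $b/2\pi$.

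The analytic eigenvalue branches of $D_t$ satisfy $\lambda_j'(t)=\langle\psi_j,\sigma_3\psi_j\rangle$. Fix $E'\in\{E-2\pi,E+2\pi\}$, and let $\mathcal S_t$ be the spectral subspace of $D_t$ for $(-E',E')$. Only finitely many branches meet this interval. Integrating the spectral flow over $\lambda\in(-E',E')$ gives the exact identity
$$\frac1{2\pi}\int_0^{2\pi}\operatorname{Tr}_{\mathcal S_t}\sigma_3\,dt=\frac1{2\pi}\sum_j\int_{\lambda_j(0)}^{\lambda_j(2\pi)}1_{(-E',E')}(\lambda)\,d\lambda=\frac{bE'}{2\pi^2}.\tag{19}$$

Next we show that $\sigma_3$ is close to $1$ on most of $\mathcal S_t$. Let $\varphi=\frac12(1-\sigma_3)\psi$. Identity (3) for $D_t$, with $\Pi$ its magnetic momentum, gives
$$\|\Pi\varphi\|^2+b\|\varphi\|^2=\langle D_t\psi,D_t\varphi\rangle+\langle\psi,\sigma\cdot\beta\,\varphi\rangle .$$
Since $|D_t\varphi|\le\sqrt3|\Pi\varphi|$,
$$b\|\varphi\|^2\le\|D_t\psi\|^2+\int|\beta||\psi|^2.\tag{20}$$

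Diagonalize the form $\int|\beta||\psi|^2$ on $\mathcal S_t$, and let $\mathcal S'$ be the span of the eigenvectors with eigenvalue greater than $b/E$. If $X=L^\infty$ and $\varepsilon\le1/E$, then $\mathcal S'=\{0\}$. If $X=BV$, note that nonzero $\psi\in\mathcal S'$ satisfy
$$\|D_t\psi\|^2<\int V|\psi|^2,\qquad V=4E^3|\beta|/b .$$
For small $\varepsilon$ we have $\|V\|_{3/2}\le1$. Localization with a fixed partition of unity on $T$, followed by (18), gives $\dim\mathcal S'\le Cb$.

On $\mathcal S_t\ominus\mathcal S'$, (20) gives $\|\varphi\|^2\le5E^{-1}\|\psi\|^2$. Therefore
$$(1-10/E)\dim\mathcal S_t-Cb\le\operatorname{Tr}_{\mathcal S_t}\sigma_3\le\dim\mathcal S_t .$$
By (19), the mean of $\dim\mathcal S_t$ over $t$ is $bE/2\pi^2+O(b)$ for both choices of $E'$. Since $\|D_t-D\|\le2\pi$, the number $N_T(E)$ lies between these two means. ∎

### 4.2. Dirichlet cubes

Call a field on $\mathbb B$ *$\varepsilon$-flat of strength $b\ge0$* if
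$$B=be+\beta,\qquad\|\beta\|_{X(\mathbb B)}\le\varepsilon(1+b),$$
where $e$ is a constant unit vector. Write $Y\preceq Y'$ if, for every $\delta>0$ and every sufficiently large $E$, there is $\varepsilon>0$ such that
$$Y\le Y'+\delta(E^3+bE)\quad\text{for all $\varepsilon$-flat fields of any strength $b$.}$$
Write $Y\simeq Y'$ if this holds in both directions.

**Lemma 6.** *Uniformly over cubes $Q$ centred at $0$ with side in $[1,2]$, we have $N(A,E^2;Q)\simeq|Q|P_0(b,E^2)$.*

*Proof.* Put $P=P_0(b,E^2)$. By homogeneity and (P), bounded changes of $b$ and $E$ change $P$ by $o(E^3+bE)$ as $E\to\infty$, uniformly in $b$. Rotate so that $e=e_3$.

Fix concentric axis-parallel open cubes $Q_1\Subset Q_2\Subset\mathbb B$, and take $\zeta\in C_c^\infty(Q_2)$ equal to $1$ on $Q_1$. Increase $b$ by a bounded amount to a value $b'$ whose flux through a face of $Q_2$ is a positive multiple of $2\pi$. With $a$ as in (17), extend $\zeta a$ periodically from $Q_2$ and put
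$$A'=(0,b'x_1,0)+\zeta a .$$
On $Q_1$ the potentials $A$ and $A'$ differ by a gradient and a bounded field. Passing between them therefore costs only a bounded change of $E$.

By (17) and Lemma 5, rescaled, the count for $A'$ on the torus with cell $Q_2$ is $\simeq|Q_2|P$. It dominates the Dirichlet count on $Q_1$. Since $Q_2$ can be arbitrarily close to $Q_1$,
$$N(A,E^2;Q_1)\preceq|Q_1|P.\tag{21}$$

For the converse, cover this torus by $Q_1$ and finitely many small axis-parallel cubes of total volume at most $2|Q_2\setminus Q_1|$. The periodic field $\operatorname{curl}A'$ is $C\varepsilon$-flat on $\mathbb B$, so (21) applies to it on each small cube. Localization adds only a constant to $E^2$. Hence
$$|Q_2|P\preceq N(A,E^2;Q_1)+2|Q_2\setminus Q_1|P .$$
Letting $Q_2$ shrink to $Q_1$ gives $N(A,E^2;Q_1)\simeq|Q_1|P$.

Finally, let $Q$ have any orientation, and fix a grid of small mesh $\ell$. Bound $N(A,E^2;Q)$ from below using the grid cubes inside $Q$. Bound it from above by localizing to the grid cubes near $Q$, each enlarged by the factor $1+\ell$. The volume errors are $O(\ell)$, uniformly in $Q$. Let $\ell\to0$. ∎

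### 4.3. Constant potentials

From now on put $s=\mu h$ and $t=\mu/h=s/h^2$.

**Lemma 7.** *Let $Q_0$ be a cube. Suppose that, near $\overline{Q_0}$, the field $B$ is either of bounded variation, or continuous and nowhere zero. Then* (W) *holds on $Q_0$ for every constant potential $v$ and every $\gamma\ge0$.*

*Proof.* We may assume $v>0$. We may also assume $\gamma=0$, since the other cases follow by integration in $\lambda$ and dominated convergence.

Fix a small $\delta>0$, then a large $E$, then a small $\varepsilon$. Tile space by cubes $Q$ with centres $x_Q$ and side $r=Eh/\sqrt v$. Rescaling $Q$ to the unit cube $\square$ turns the energy $v/h^2$ into $E^2$. It turns the field $tB$ into
$$\operatorname{curl}A_Q(y)=tr^2B(x_Q+ry)=tr^2\bar B_Q+\beta_Q(y),$$
where $\bar B_Q$ is the mean of $B$ on $\mathbb B(x_Q,2r)$. Put $b_Q=tr^2|\bar B_Q|$. Localization gives
$$\sum_{Q\subset Q_0}N(A_Q,E^2;\square)\le M_0^{h,\mu}(v;Q_0)\le\sum_{\operatorname{dist}(Q,Q_0)<r}N\big(A_Q,E^2+C_\delta;(1+\delta)\square\big).$$
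If the rescaled field is $\varepsilon$-flat, Lemma 6 shows that both counts for that tile equal $P_0(b_Q,E^2)+O(\delta(E^3+b_QE))$.

If $B$ is continuous and nowhere zero, all these tiles are $\varepsilon$-flat with $X=L^\infty$ once $h$ is small, whatever the value of $\mu$.

If $B$ is of bounded variation, take $X=BV$. Poincaré's inequality and scaling give
$$\|\beta_Q\|_{BV(\mathbb B)}\le Ct\int_{\mathbb B(x_Q,2r)}|\nabla B| .$$
On a tile that is not flat, $1+b_Q<\varepsilon^{-1}\|\beta_Q\|_{BV}$. By (18), both counts and $P_0(b_Q,E^2)$ are then at most $C_{\delta,E,\varepsilon}\|\beta_Q\|_{BV}$. All such tiles together therefore contribute $O(t)$. This is negligible, because $h^3t=hs$.

By homogeneity, $h^3P_0(b_Q,E^2)=r^3P_0(s|\bar B_Q|,v)$. The step function with values $\bar B_Q$ converges to $B$ in $L^1$ near $\overline{Q_0}$. By (P), for either range of summation,
$$h^3\sum_QP_0(b_Q,E^2)=\int_{Q_0}P_0(s|B|,v)\,dx+o(1+s),$$
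uniformly in $s$. The remaining errors, multiplied by $h^3$, sum to at most $C\delta(1+s)$, with $C$ depending only on $B$, $v$ and $Q_0$. Let $\delta\to0$. ∎

### 4.4. General potentials

Suppose first that $V$ is continuous and $V\le0$ outside a closed cube $Q_*$. Divide $Q_*$ into small cubes $Q_i$, and let $Q_i'$ be slight enlargements. In each case of Theorem 2, Lemma 7 applies to these cubes once they are small enough. For $\delta>0$ and small $h$, localization gives
$$\sum_iM_\gamma^{h,\mu}\big(\inf_{Q_i}V;Q_i\big)\le M_\gamma^{h,\mu}(V)\le\sum_iM_\gamma^{h,\mu}\big(\sup_{Q_i'}V+\delta;Q_i'\big)+M^{h,\mu}_\gamma(V+h^2F;Q_*^c).\tag{22}$$
Here $F\ge0$ is bounded, compactly supported, and independent of $h$ and $\mu$. Apply Lemma 7 and (P), then let the mesh, the enlargements and $\delta$ tend to zero. This proves (W), provided the last term in (22) is $o(h^{-3}(1+s))$ uniformly in $s$.

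**Case (b).** Choose $Q_*$ so that $V\le-c<0$ outside it. The last term in (22) vanishes for small $h$.

**Case (a).** Apply (1) with $\eta^2=\delta/(1+s)$, where $0<\delta\le1$. For any $W\in L^p$,
$$\frac{h^3M_\gamma^{h,\mu}(W)}{1+s}\le C\Big(\delta^{-1}\|W\|_p^p+\delta^{\gamma+1/2}\|B\|_p^p+h^{1+\gamma}I_\gamma(B)\Big).\tag{23}$$
So the left side tends to zero, uniformly in $\mu$, when $h\to0$ and $\|W\|_p\to0$. Taking $W=h^2F$ controls the last term in (22). This proves (W) on $\Omega$ for $V\in C_c(\Omega)$, because the cubes that contribute to the lower bound lie in $\Omega$.

Splitting the quadratic form gives, for $0<\kappa<1$,
$$M_\gamma^{h,\mu}(V_1+V_2;\Omega)\le M_\gamma^{h,\mu}\Big(\frac{V_1}{1-\kappa};\Omega\Big)+M_\gamma^{h,\mu}\Big(\frac{V_2}\kappa;\Omega\Big).$$
Given $V\in L^p(\Omega)$ and $V'\in C_c(\Omega)$, apply this to the two decompositions
$$V=V'+(V-V'),\qquad(1-\kappa)V'=(1-\kappa)V+(1-\kappa)(V'-V).$$
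Let $h\to0$, then $V'\to V$ in $L^p$, then $\kappa\to0$. By (23) and (P), this proves (W).

**Case (c).** The main theorem of [ES3] states that
$$M_1(A,V)\le C\int\Big(V_+^{5/2}+|B|V_+^{3/2}+(|B|+L^{-2})L^{-1}V_+\Big).$$
Here $L(x)$ is the supremum of the radii $\ell$ such that, on $\mathbb B(x,\ell)$, either $\ell^2\sup|B|\le1$, or $\ell^k\sup|\nabla^kB|\le\inf|B|$ for $k=1,\dots,4$.

Apply this to the field $tB$. The second alternative gives $L(x)\ge c|B(x)|$. Where $|B(x)|\le(1+t)^{-1/3}$, the first gives $L(x)\ge c(1+t)^{-1/3}$. Thus $(t|B|+L^{-2})L^{-1}\le C(1+t)$ everywhere, and
$$\frac{h^3M_1^{h,\mu}(W)}{1+s}\le C\int\big(|W|^{5/2}+|W|\big)\qquad(h\le1).$$
Use this in place of (23), and approximate $V$ in $L^1\cap L^{5/2}$. The rest of the argument is that of case (a). ∎

## 5. Proof of Theorem 3

We use the zero modes of Loss and Yau [LY], with the multiplicities found in [AMN, ES5]. Put $w=1+|x|^2$ and
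$$u=\begin{pmatrix}1+ix_3\\ ix_1-x_2\end{pmatrix},\qquad z_1=\frac{2(x_1+ix_2)}w,\qquad z_2=\frac{2x_3+i(|x|^2-1)}w .$$
Let $\psi_0=w^{-3/2}u$ and $A_0=w^{-2}\langle u,\sigma u\rangle$. Direct computation gives $|u|^2=w$, $|z_1|^2+|z_2|^2=1$, and
$$-i\sigma\cdot\nabla\psi_0=\frac3w\psi_0,\qquad-i(\sigma\cdot\nabla z_k)\psi_0=\frac2wz_k\psi_0,\qquad\sigma\cdot A_0\,\psi_0=\frac1w\psi_0 .$$
Hence the $l+1$ spinors
$$\psi_{l,j}=z_1^{l-j}z_2^j\psi_0,\qquad0\le j\le l,$$
are zero modes of $D_{(2l+3)A_0}$. Since $\nabla\operatorname{curl}A_0\in L^1$, this shows that the kernel bound in (2) has the right order.

Restrict to $j\le l/2$. For $|x|\ge32$ we have $|z_1|\le1/16$, so $|\psi_{l,j}|\le4^{-l}|\psi_0|$. On the nonempty open set $\{|z_1|,|z_2|>1/2\}\subset\mathbb B(0,4)$ we have $|\psi_{l,j}|\ge2^{-l}|\psi_0|$.

Let $\chi$ be a radial cutoff equal to $1$ on $\mathbb B(0,32)$. Integration in the angle around the $x_3$-axis shows that the spinors $\chi\psi_{l,j}$ are mutually orthogonal. So are their images $-i(\sigma\cdot\nabla\chi)\psi_{l,j}$ under $D_{(2l+3)A_0}$. Cut off $A_0$ outside $\operatorname{supp}\chi$ and rescale. We obtain a fixed $a\in C_c^\infty(\square;\mathbb R^3)$ and, for every $l$, a space of spinors supported in $\square$, of dimension at least $l/2$, on which
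$$\|D_{(2l+3)a}\psi\|\le C2^{-l}\|\psi\|.\tag{24}$$

Choose disjoint cubes $Q_k$ of side $2^{-k}$, $k\ge3$, in the unit ball. Divide $Q_k$ into cubes of side $r_k$, so small that
$$\omega(r_k)/r_k\ge k8^k .$$
On each such small cube, with centre $y$, put
$$A(x)=r_k\,\omega(r_k)\,a\big((x-y)/r_k\big),$$
and put $A=0$ elsewhere. By concavity, the field of each piece has modulus of continuity at most $C\omega(r_k)\min(1,r/r_k)\le C\omega(r)$. The supports are disjoint, so $B=\operatorname{curl}A$ has modulus at most $2C\omega$.

Choose $l_k\ge1$ with $C2^{-l_k}/r_k\le1/k$, and put
$$t_k=\frac{2l_k+3}{r_k^2\,\omega(r_k)}.$$
Apply (24) in all the small cubes of $Q_k$. This gives a space on which $\|D_{t_kA}\psi\|\le\|\psi\|/k$, of dimension at least
$$8^{-k}r_k^{-3}\,l_k/2\ge kt_k/10 .$$
Now fix $h$, and let $\mu_k=ht_k$, which tends to infinity. On this space the quadratic form of $h^2D_{t_kA}^2-V$ is at most $(h^2/k^2-1)\|\psi\|^2$. For large $k$ the min–max principle gives
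$$M_\gamma^{h,\mu_k}(V)\ge2^{-\gamma}\,\frac{k\mu_k}{10h}.$$
This proves the theorem. ∎
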